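# The entropy of reduced pipe dreams and Stanley's limit conjecture for Schubert polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Stanley's conjecture that $n^{-2}\log\max_{w\in S_n}\mathfrak S_w(1,\dots,1)$ converges. More generally, $n^{-2}\log\mathfrak S_w(1,\dots,1)$ converges along every sequence of permutations with a permuton limit. Stanley's limit is strictly larger than the constant for layered permutations, which was its expected value. We also compute exactly the entropy per site of reduced pipe dreams in a square. This lowers the upper bound on Stanley's limit, in base 2, from about $0.377$ to about $0.3081$.

## 1. Introduction

Lascoux [Las] expressed certain six-vertex partition functions as Schubert polynomials. In the form this connection has since taken [LLS, Wei],
$$\Upsilon_w:=\mathfrak S_w(1,\dots,1)$$
counts the domain-wall ice configurations whose paths realize $w$ and cross pairwise at most once. Put
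$$u(n)=\max_{w\in S_n}\Upsilon_w,\qquad a(n)=\sum_{w\in S_n}\Upsilon_w .$$
Since $u(n)\le a(n)\le n!\,u(n)$, the growth rate of $u(n)$ is the entropy of this "reduced ice".

### Previous results

Stanley [Sta] showed that all limit points of $n^{-2}\log_2u(n)$ lie in $[1/4,1/2]$. He asked whether the limit exists (see [MPP, Conjecture 1.1]) and what the maximizers look like.

Merzon and Smirnov [MS] conjectured that the maximizers are *layered*, that is, direct sums of decreasing permutations. Morales, Pak and Panova [MPP] proved that the maximum over layered permutations is $\exp((\gamma_{\rm lay}+o(1))n^2)$, where $\gamma_{\rm lay}/\log 2=0.293236\ldots$. This was the best lower bound. The best upper bound, $\log_2(3\sqrt3/4)\approx0.377$, comes from counting all alternating sign matrices; see [MPPY, §6].

Anderson, Panova and Petrov [APP] disproved the Merzon–Smirnov conjecture at $n=17$. On the basis of simulations, they still expected the limit to exist and to equal the layered constant. Both questions were listed as open in November 2026 [Inv].

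### New results

Logarithms are natural from now on. A *permuton* is a probability measure $\mu$ on $[0,1]^2$ with uniform marginals. Put $C_\mu(x,y)=\mu([0,x]\times[0,y])$ and $d(\mu,\nu)=\|C_\mu-C_\nu\|_\infty$. We identify $w\in S_n$ with the permuton that spreads mass $1/n$ uniformly over each cell $(i,w(i))$ of the $n\times n$ grid. Write $\ell(w)$ for the number of inversions, and set
$$\sigma(w)=n^{-2}\log\Upsilon_w .$$

**Theorem A.** There is a continuous function $\mathcal S$ on the space of permutons such that $\max_{w\in S_n}|\sigma(w)-\mathcal S(w)|\to0$. In particular, the limit
$$\gamma=\lim_{n\to\infty}n^{-2}\log u(n)$$
exists and equals $\max\mathcal S$.

**Theorem B.** $\gamma>\gamma_{\rm lay}$. Thus no limit of layered permutations maximizes $\mathcal S$.

**Theorem C.** Let $Z_n$ be the number of tilings of an $n\times n$ square by crosses and elbows in which no two pipes cross twice. Then
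$$\lim_{n\to\infty}\frac{\log Z_n}{n^2}=f:=\frac2\pi\int_0^\infty\frac{K_0(2t)}{I_0(2t)}\,\frac{\sin t}{t}\,dt\approx0.4271,$$
where $I_0,K_0$ are the modified Bessel functions. Moreover $\gamma\le f/2$.

Together these give
$$0.293236\ldots<\lim_{n\to\infty}\frac{\log_2u(n)}{n^2}\le\frac{f}{2\log2}\approx0.3081 .$$
We do not determine the exact value of $\gamma$, and we make no attempt to quantify the gap in Theorem B.

Theorem A also gives asymptotics for the number $\operatorname{red}(w)$ of reduced words of an arbitrary permutation. For skew shapes, which correspond to 321-avoiding permutations, compare [MPT].

**Corollary D.** If $w_n\in S_n$ converges to $\mu$, then $n^{-2}\log\bigl(\operatorname{red}(w_n)/n^{\ell(w_n)}\bigr)$ converges to a finite limit depending only on $\mu$.

The proof of Theorem A adapts the dilation of locally linear environments used by Basu, Ganguly and Sly [BGS] in first passage percolation. Theorem B follows from a surgery at the interface of two layers. For Theorem C we pass to a cylinder, where the problem is governed by a totally positive Toeplitz matrix. We find its asymptotics from the electrostatic potential of a point charge in a tube.

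## 2. Preliminaries

We use standard facts about permutons [HKMRS]. They form a compact metric space, on which the inversion density is continuous. For each $\eta>0$, the set $S_n$ is $\eta$-dense in this space for large $n$.

Let $\operatorname{ent}(t)$ be the binary entropy of $\min(t,1/2)$. It is concave and nondecreasing, and an $N$-element set has at most $e^{N\operatorname{ent}(t)}$ subsets of size at most $tN$.

### Tilings

A *tiling* fills each cell of a rectangle with a *cross* (left to right, bottom to top) or an *elbow* (left to top, bottom to right). We identify a tiling with its set of crosses.

Label the entering pipes $1,2,\dots$, going down the left side and then rightwards along the bottom. Number the exits rightwards along the top and then down the right side. A tiling is *reduced* if no two pipes cross twice. Equivalently, at each cross the pipe from the left has the smaller label.

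Give the cell in row $i$ from the top and column $j$ the letter $i+j-1$. Reduced tilings are then reduced subwords of a fixed word in the simple transpositions $s_a$. We use three standard facts.

* For $w\in S_n\subset S_{2n}$, let $\mathrm{RP}(w)$ be the set of reduced $n\times n$ tilings with permutation $w$. Then $\mathfrak S_w=\sum_{D\in \mathrm{RP}(w)}\prod_{(i,j)\in D}x_i$, and all crosses satisfy $i+j\le n$ [BB].
* (Subword property.) If $v\le w$ in Bruhat order, every reduced tiling for $w$ contains one for $v$. Here $v\le w$ means $r_v\ge r_w$, where $r_w(p,x)=\#\{i\le p:w(i)\le x\}$.
* (Macdonald's identity [Mac, (6.11)].) We have $\ell(w)!\,\Upsilon_w=\sum a_1\cdots a_{\ell(w)}$, summed over the reduced words of $w$.

**Lemma 1.** For every $\varepsilon>0$ there is $\delta>0$ such that $|\sigma(v)-\sigma(w)|\le\varepsilon$ for all $n$ and all $v,w\in S_n$ with $d(v,w)\le\delta$.

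*Proof.* Let $z\in S_n$ satisfy $\ell(z)\le tn^2$. The Demazure product $w*z$ is a length-additive product $wz'$ with $\ell(z')\le \ell(z)$. It also satisfies $w*z\ge wz$, with length difference at most $2tn^2$. Macdonald's identity and then the subword property give
$$\Upsilon_w\le\binom{\ell(w*z)}{\ell(z')}\Upsilon_{w*z},\qquad \Upsilon_{w*z}\le e^{n^2\operatorname{ent}(2t)}\Upsilon_{wz}.$$
Applying this also to $wz$ and $z^{-1}$ gives $|\sigma(w)-\sigma(wz)|\le2\operatorname{ent}(2t)$. The same holds for left multiplication, since $\Upsilon_w=\Upsilon_{w^{-1}}$.

Now cut $\{1,\dots,n\}$ into $K$ nearly equal intervals. In each of the $K^2$ resulting blocks, the numbers of points of $v$ and of $w$ differ by at most $4\delta n$. Match points within blocks as far as possible, and match the rest arbitrarily. This writes $v=z_1wz_2$, where each $z_i$ keeps all but $4K^2\delta n$ elements in their own intervals. Hence $\ell(z_i)\le(1/K+4K^2\delta)n^2$. Take $K$ large and then $\delta$ small. ∎

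### Heights and chains

The *reduction* $D^\circ\subseteq D$ of a tiling $D$ is obtained by processing the cells in the direction of the pipes. A cross is replaced by an elbow whenever the pipe from the left has the larger label.

Fix $p$, and call a pipe of $D^\circ$ *marked* if its label is at most $p$. Define a *height function* $\varphi$ on lattice vertices, up to an additive constant, as follows. It increases by $1$ on a rightward step across a marked pipe, and on an upward step across an unmarked pipe. On other rightward and upward steps it is unchanged.

We use Cartesian coordinates for vertices. For $z\le z'$ coordinatewise, let $L_D(z,z')$ be the largest size of a chain of elbows of $D$ in the rectangle $[z,z']$, each strictly north and strictly east of the preceding one. The next lemma is a form of the antidiagonal description of pipe dreams [KM]; see also [Tis].

**Lemma 2.** We have $L_D(z,z')\le\varphi(z')-\varphi(z)$, with equality if $\varphi$ is constant on the left and bottom sides of $[z,z']$. In particular, if $D$ is an $n\times n$ tiling and $D^\circ$ has permutation $w\in S_{2n}$, then
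$$r_w(p,x)=L_D\bigl((0,n-p),(x,n)\bigr)\qquad(p,x\le n).\tag{1}$$

*Proof.* At a cross of $D$, the larger label leaves through the top in $D^\circ$. Checking the four markings of the inputs gives, for the corners of any cell,
$$\varphi(NE)=\begin{cases}\max(\varphi(NW),\varphi(SE))&\text{at a cross of }D,\\ \varphi(SW)+1&\text{at an elbow of }D.\end{cases}$$
The function $L_D(z,\cdot)$ satisfies the same monotone recursion and vanishes on the left and bottom sides. Induction gives the first statement. For (1), mark the labels at most $p$. ∎

## 3. Locally linear tilings

Fix an even integer $K$ and $\varepsilon>0$, and let $K$ divide $n$. In a reduced $n\times n$ tiling, split the $2n$ labels into $K$ equal intervals, called *colours* $1,\dots,K$. For $0\le c\le K$, let $\varphi_c$ be the height function that marks the colours at most $c$. Extend it bilinearly to each cell.

For $q\mid n$, cut the square into $q^2$ boxes of side $m=n/q$. Consider a box with southwest corner $z_0$. Let $A_c$ and $B_c$ be the proportions of pipes of colour at most $c$ on its bottom and left sides respectively. Put $g_c=(A_c,1-B_c)$. Call the box *good* if
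$$|\varphi_c(z)-\varphi_c(z_0)-g_c\cdot(z-z_0)|\le\varepsilon m\quad\text{for all $c$ and all $z$ in the box},\tag{2}$$
and *bad* otherwise.

**Lemma 3.** There is a finite set $\mathcal Q$ of positive integers, depending only on $K$ and $\varepsilon$, with the following property. If $n$ is divisible by $n_0=K\prod_{q\in\mathcal Q}q$, then every reduced $n\times n$ tiling has at most $\varepsilon q^2$ bad boxes for some $q\in\mathcal Q$.

*Proof.* The maps $z\mapsto n^{-1}(\varphi_c(nz)-\varphi_c(0))_{c}$ lie in a fixed set of Lipschitz maps $[0,1]^2\to\mathbb R^{K+1}$ that is compact in the uniform norm. By Rademacher's theorem, any map in this set is differentiable almost everywhere. So for some $q$ it has an affine approximation, with error less than $\varepsilon/(6q)$, on all but at most $\varepsilon q^2$ grid squares of side $1/q$.

The same $q$ works in a neighbourhood of the map, and finitely many such neighbourhoods cover the set. Finally, replacing an affine approximation by the affine interpolant at the SW, SE and NW corners multiplies the error by at most $6$. That interpolant is the one in (2). ∎

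Choose such a $q$ for each tiling. Its *type* consists of $q$, the set of good boxes, and the pipe labels along all sides of all boxes. There are $e^{O(n\log n)}$ types. The type determines the vectors $g_c$. It also determines which pairs of pipes cross in each box.

Let $\mathcal T$ be a set of reduced tilings of one type, and let $\mathcal T_Q$ be the set of their restrictions to the box $Q$. Then
$$|\mathcal T|\le2^{\varepsilon n^2}\prod_{Q\text{ good}}|\mathcal T_Q|.\tag{3}$$

Fix a good box $Q$, and form any rectangular array whose $m\times m$ blocks are members of $\mathcal T_Q$. This tiling need not be reduced, but for all $c$ and all $z\le z'$ it satisfies
$$L(z,z')\le g_c\cdot(z'-z)+2\varepsilon\bigl(\|z'-z\|_1+3m\bigr).\tag{4}$$
Indeed, a chain lies on a path from $z$ to $z'$ with steps $(1,0),(0,1),(1,1)$, whose diagonal steps are the elbows of the chain. The path splits into at most $\|z'-z\|_1/m+3$ pieces, each inside one block. Apply Lemma 2 and (2) to each piece.

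## 4. Existence of the limit

**Proposition 4.** For every $\delta>0$ there is $n_0$ with the following property. For every sufficiently large multiple $n$ of $n_0$, every $w\in S_n$ and every $k\ge1$, some $v\in S_{kn}$ satisfies $d(v,w)\le\delta$ and $\sigma(v)\ge\sigma(w)-\delta$.

*Proof.* Choose $K$ and $\varepsilon$ so that $\eta=24\varepsilon+2/K$ is small, and take $n_0$ from Lemma 3. Let $\mathcal T\subseteq\mathrm{RP}(w)$ be a largest subset of one type. Then $\log|\mathcal T|\ge\log\Upsilon_w-O(n\log n)$. Let $\varphi_c$ be the height functions of one fixed member of $\mathcal T$. Put $N=kn$.

*Construction.* Build $N\times N$ tilings $D$ as follows. Replace each good box $Q$ by an arbitrary $k\times k$ array of members of $\mathcal T_Q$. Replace each bad box by a $km\times km$ block of crosses. Finally, fill the top $\lceil2\sqrt\eta N\rceil$ rows and the leftmost $\lceil2\sqrt\eta N\rceil$ columns with crosses.

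By (3), for large $n$ the resulting family $\mathcal D$ satisfies
$$\log|\mathcal D|\ge k^2\log|\mathcal T|-6\sqrt\eta N^2,\qquad |D|\le k^2\ell(w)+6\sqrt\eta N^2\quad(D\in\mathcal D).\tag{5}$$

*Rank bound.* Let $\tilde w$ be the permutation of $D^\circ$, and let $p=2nc/K\le n$. A path from $(0,N-kp)$ to $(X,N)$ splits into at most $2q$ pieces, each inside one enlarged box. A piece from $z$ to $z'$ collects at most
$$k\bigl(\varphi_c(z'/k)-\varphi_c(z/k)\bigr)+12\varepsilon km$$
elbows. In a good box this follows from (4) and (2). In a bad box it holds because there are no elbows and $\varphi_c$ is nondecreasing.

Summing over the pieces and using (1) gives $r_{\tilde w}(kp,X)\le NC_w(p/n,X/N)+24\varepsilon N$. An arbitrary row index can be rounded up to a multiple of $2N/K$. The filled rows and columns give a second bound. Thus, for $x,y\in N^{-1}\mathbb Z\cap[0,1]$,
$$N^{-1}r_{\tilde w}(Nx,Ny)\le\min\Bigl\{C_w(x,y)+\eta,\ \bigl(\min(x,y)-2\sqrt\eta\bigr)_+\Bigr\}.\tag{6}$$

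*A common lower bound in Bruhat order.* Let $\mu'$ be the permuton with
$$C_{\mu'}(x,y)=(1-\sqrt\eta)\,C_w(x,y)+\sqrt\eta\,\min(x,y).$$
Choose $v\in S_N$ with $d(v,\mu')\le\eta$. Then $d(v,w)\le\eta+\sqrt\eta$.

Wherever the left side of (6) is positive, average the two bounds with weights $1-\sqrt\eta$ and $\sqrt\eta$. This shows that the left side is at most $C_{\mu'}-\eta\le C_v$. So $r_{\tilde w}\le r_v$ when both arguments are at most $N$. If an argument exceeds $N$, then $r_v$ equals the smaller argument and the inequality is automatic. Hence $v\le\tilde w$.

By the subword property, every $D\in\mathcal D$ contains a member of $\mathrm{RP}(v)$. By (5) and continuity of the inversion density, $|D|-\ell(v)\le\beta N^2$, where $\beta$ is arbitrarily small if $\eta$ is small and $n$ is large. Therefore
$$|\mathcal D|\le\Upsilon_v\,e^{N^2\operatorname{ent}(\beta)}.$$
Combining this with (5) proves the proposition. ∎

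**Proof of Theorem A.** Let $(v_i)$ and $(w_j)$ be sequences of permutations whose sizes tend to infinity, both converging to $\mu$. Appending $o(n)$ fixed points to a permutation of size $n$ preserves $\Upsilon$. It changes $\sigma$ and the permuton by $o(1)$.

Given $\varepsilon>0$, take $\delta\le\varepsilon$ from Lemma 1, and take $n_0$ from Proposition 4 for $\delta/2$. Pad each $w_j$ so that its size is a multiple of $n_0$. Fix a large $j$, and pad each $v_i$ so that its size is a multiple of the size of $w_j$. For large $i$ we have $d(v_i,w_j)\le\delta/2$. Proposition 4 and Lemma 1 then give $\sigma(v_i)\ge\sigma(w_j)-2\varepsilon$. Hence
$$\liminf_i\sigma(v_i)\ge\limsup_j\sigma(w_j).$$

So $\sigma$ has one limit $\mathcal S(\mu)$ along all such sequences. If $\mu_j\to\mu$, choose $w_j$ of size at least $j$ with $d(w_j,\mu_j)\le1/j$ and $|\sigma(w_j)-\mathcal S(\mu_j)|\le1/j$. This shows that $\mathcal S$ is continuous. Uniform convergence follows from compactness, and $\gamma=\max\mathcal S$ follows from density. ∎

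**Proof of Corollary D.** Write $\times$ for direct sum and $1^k$ for the identity of $S_k$. Let $\ell=\ell(w_n)$. For a positive integer $\kappa$, Macdonald's identity gives
$$\log\Upsilon_{1^{\kappa n}\times w_n}=\log\frac{\operatorname{red}(w_n)\,(\kappa n)^\ell}{\ell!}+O(n^2/\kappa),$$
with an absolute implied constant. After division by $n^2$, the left side converges by Theorem A. The ratio $\ell/n^2$ also converges. Letting $\kappa\to\infty$ shows that $n^{-2}\log(\operatorname{red}(w_n)n^\ell/\ell!)$ has a finite limit depending only on $\mu$. Now apply Stirling's formula. ∎

## 5. Layered permutations are not asymptotically optimal

Let $w_0^{m}$ be the decreasing permutation in $S_m$. We first show that crosses are sparse near the edges of a layer.

**Lemma 5.** Let $k\ge1$ and $0<i<m$. In a uniformly random member of $\mathrm{RP}(1^k\times w_0^m)$, each cell with letter $k+i$ is a cross with probability at most $\frac{4}{\pi k}\sqrt{i(m-i)}$.

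*Proof.* Put $w=1^k\times w_0^m$ and $i'=m-i$. For $r+c\le m+2k$, associate to the cell $(r,c)$ the chord $\{r,m+2k+1-c\}$ of an $(m+2k)$-gon. By [SS, Theorem 2.1], the elbow sets of the members of $\mathrm{RP}(w)$ are exactly the maximal sets of chords in which no $k+1$ chords cross pairwise. By rotational symmetry, the probability in question depends only on $i$. Call it $p_i$.

Let $X_a$ be the number of crosses in row $a$, and let $\partial_a$ be the divided difference. Row $a$ contains each of the letters $a,a+1,\dots$ once. Hence
$$p_i=\mathbb E(X_{k+i}-X_{k+i+1})=\frac{(\partial_{k+i}\mathfrak S_w)(1,\dots,1)}{\Upsilon_w}=\frac{\Upsilon_{ws_{k+i}}}{\Upsilon_w}.$$
By Macdonald's identity $p_i\le\binom m2/k$. So $p_i\to0$ as $k\to\infty$ with $m$ fixed.

If $v$ is dominant of shape $\lambda$, then $\Upsilon_{1^k\times v}$ counts plane partitions of shape $\lambda$ with entries at most $k$ [FK]. The two shapes here are the staircase and the staircase with one corner removed. The plane partitions correspond to $k$ nested nonintersecting Dyck paths, and removing the corner deletes one vertex on the axis. With $C_a$ the Catalan numbers, the Lindström–Gessel–Viennot lemma gives
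$$p_i=\frac{\det(C_{m+a+b}-C_{i+a}C_{i'+b})_{0\le a,b<k}}{\det(C_{m+a+b})_{0\le a,b<k}}.$$

The measure $d\omega=\frac2\pi x^{-1/2}(1-x)^{1/2}dx$ on $[0,1]$ has moments $4^{-a}C_a$. Let $P_l$ be orthogonal polynomials for $x^md\omega$. The determinant formula for a rank-one perturbation gives
$$p_i=1-\sum_{l<k}T_l=\sum_{l\ge k}T_l,\qquad T_l=\frac{\int x^iP_l\,d\omega\,\int x^{i'}P_l\,d\omega}{\int x^mP_l^2\,d\omega}.$$
The second equality uses $p_i\to0$.

Normalize $P_l$ by Rodrigues' formula,
$$x^{m-1/2}(1-x)^{1/2}P_l=\frac{d^l}{dx^l}\bigl[x^{m+l-1/2}(1-x)^{l+1/2}\bigr].$$
Write $(a)_l$ for the rising factorial and $\mathrm B$ for the beta function. Integration by parts gives
$$\int x^iP_l\,d\omega=\tfrac2\pi\,(i')_l\,\mathrm B(i+\tfrac12,l+\tfrac32),\qquad \int x^mP_l^2\,d\omega=\tfrac2\pi\, l!\,(m+l+1)_l\,\mathrm B(m+l+\tfrac12,l+\tfrac32).$$
With $g(x)=\Gamma(x+\frac12)/\Gamma(x)\le\sqrt x$, we obtain
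$$T_l=\frac2\pi\,\frac{g(i)\,g(i')\,g(l+1)\,g(m+l+\frac12)\,(m+2l+1)}{(i+l)(i'+l)(i+l+1)(i'+l+1)}.$$
The numerator of the last fraction is at most $2\sqrt{ii'}\,(m+l)(m+l+1)$. Its denominator is at least $l(m+l)(l+1)(m+l+1)$. So $T_l\le\frac{4\sqrt{ii'}}{\pi l(l+1)}$, and summing over $l\ge k$ proves the lemma. ∎

**Proof of Theorem B.** By [MPP, Theorem 1.3], there are permutations
$$w=w'\times w_0^{m_1}\times w_0^{m_2}\in S_n,\qquad w'\in S_{k_0},$$
such that $\sigma(w)\to\gamma_{\rm lay}$ and $k_0/n$, $m_1/n$, $m_2/n$ tend to positive constants. Put $k=k_0+m_1$ and $j=\lfloor\theta n\rfloor$, where $\theta>0$ is small and fixed. Implied constants below do not depend on $\theta$.

Let $D$ be uniform in $\mathrm{RP}(w)$. Read its rows from bottom to top, each from left to right. This gives a wiring diagram on positions $1,\dots,n$, in which the letter $a$ swaps positions $a$ and $a+1$. The letters $k_0$ and $k$ do not occur. Each row is an increasing word. That is, on each of some disjoint intervals of positions, it moves the leftmost pipe across all the others.

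Call the top $2j$ rows *late*. Call a pipe *special* if it occupies one of the positions $k-j+1,\dots,k+j$ just before the late rows.

*Step 1: removing crossings.* In the late rows, erase the special pipes. Draw the other pipes of the last two layers on positions $k_0+1,\dots,k-j$ and $k+j+1,\dots,n$, keeping their mutual crossings in the same rows. Let the special pipes stay in place.

By the description above, erasing pipes leaves each row an increasing word. All letters involved exceed $k_0\ge2j$, so they are available in every late row. No new pair of pipes crosses. We therefore obtain a reduced pipe dream $D'$ for a permutation in $S_n$.

*Step 2: inserting crossings.* No left special pipe crosses a right special pipe in $D'$. We may therefore insert into the late rows any reduced word that exchanges these two groups of $j$ pipes and is divided into $2j$ increasing factors. The Stanley symmetric function of this exchange is the Schur function of the $j\times j$ square. So the number of choices is
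$$s_{(j^j)}(1^{2j})=\prod_{a,b=1}^j\frac{j+a+b-1}{a+b-1}\ge(3/2)^{j^2}.$$
The result is reduced. It determines both $D'$ and the inserted word, because they use disjoint ranges of letters in the late rows. Writing $H$ for Shannon entropy, we get
$$\log a(n)\ge H(D')+j^2\log(3/2).\tag{7}$$

*Step 3: the information lost in Step 1.* Record the change of position of each special pipe in each late row. These $4j^2$ increments, together with $D'$, determine the position of every pipe after every row. They therefore determine $D$. Let $\Delta$ be one of these increments, chosen uniformly at random. Subadditivity and concavity of entropy give
$$H(D')\ge\log\Upsilon_w-4j^2H(\Delta).\tag{8}$$

Let $Y$ count the late crosses of $D$ with letters in $[k-2j,k+2j]$. The crosses of the last two layers are uniform in $\mathrm{RP}(1^{k_0}\times w_0^{m_1})$ and $\mathrm{RP}(1^k\times w_0^{m_2})$ respectively. So Lemma 5 gives $\mathbb EY=O(j^2\sqrt\theta)$.

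A special pipe that meets a late cross outside this range of letters must first meet at least $j$ late crosses inside it. There are thus at most $2Y/j$ such pipes. The number of nonzero increments is at most $2Y+2j\cdot2Y/j=6Y$. Hence
$$\beta:=\mathbb P(\Delta\ne0)=O(\sqrt\theta).$$

Every increment is at least $-1$, so the absolute values of the increments of one pipe sum to at most $n+4j$. Thus $\mathbb E|\Delta|=O(1/\theta)$. A nonzero integer random variable with mean absolute value $\lambda$ has entropy at most $\log(2e\lambda)$. Therefore
$$H(\Delta)\le\operatorname{ent}(\beta)+\beta\log\frac{2e\,\mathbb E|\Delta|}{\beta}=O\bigl(\sqrt\theta\log(1/\theta)\bigr).$$

Combining (7) and (8), and letting $n\to\infty$, gives
$$\gamma\ge\gamma_{\rm lay}+\theta^2\Bigl(\log\tfrac32-O\bigl(\sqrt\theta\log(1/\theta)\bigr)\Bigr).$$
For small $\theta$, the right side exceeds $\gamma_{\rm lay}$. ∎

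## 6. From the square to the cylinder

Consider tilings of an infinite horizontal strip with $T$ rows that have horizontal period $m$ and an elbow in every row. Let $Z^{\rm cyl}_m(T)$ count the reduced ones. Reading their crosses identifies them with reduced products of $T$ cyclically decreasing elements of the affine symmetric group $\tilde S_m$.

We use the following known facts about the $(m-1)$-Schur functions $\mathsf s_w$. They form a basis of $\mathbb R[h_1,\dots,h_{m-1}]$, indexed by the *Grassmannian* elements, the minimal representatives of $\tilde S_m/S_m$. Write $s_{k\times l}$ for the Schur function of the rectangle with $k$ rows and $l$ columns.

1. The coefficient of $\mathsf s_w$ in $h_{r_1}\cdots h_{r_T}$ counts the length-additive factorizations of $w$ into cyclically decreasing elements of lengths $r_1,\dots,r_T$ [LM, Lam].
2. Each $s_{k\times l}$ with $k+l\le m$ is one of the $\mathsf s_w$. Every $\mathsf s_w$ is a monomial in the $s_{k\times(m-k)}$ times one of finitely many fixed basis elements [LM].
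3. There is a real algebra homomorphism $\chi$, positive on every $\mathsf s_w$, with $\chi(s_{k\times(m-k)})=1$ for all $k$. This is Rietsch's parametrization of totally positive Toeplitz matrices [Rie], in the form given by Lecouvey and Tarrago [LT].

Put $\Lambda_m=\chi(1+h_1+\dots+h_{m-1})$. Then
$$\log Z^{\rm cyl}_m(T)=T\log\Lambda_m+O_m(\log T).\tag{9}$$
To see this, apply $\chi$ to $(1+h_1+\dots+h_{m-1})^T$. By facts 2 and 3, the numbers $\chi(\mathsf s_w)$ take finitely many values, all positive. So fact 1 gives (9) for the tilings with Grassmannian product. Every reduced tiling contains one of these after deletion of at most $\binom m2$ crosses per period, by the subword property. This costs only a factor polynomial in $T$.

Cutting one period into $m\times m$ squares and using (9) gives
$$Z_m\ge\Lambda_m^m.\tag{10}$$

**Proposition 6.** $\displaystyle\limsup_{n\to\infty} n^{-2}\log Z_n\le\limsup_{m\to\infty} m^{-1}\log\Lambda_m$.

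*Proof.* Since $Z_n$ is nondecreasing, we may take $n$ to be a large multiple of $n_0$ in the setting of Section 3. In particular $m\ge1/\varepsilon$. Let $\mathcal T$ be a largest set of reduced $n\times n$ tilings of one type.

Let $e_Qm^2$ be the number of crosses in the box $Q$ between pipes of the same colour. By reducedness, the average of $e_Q$ over all boxes is at most $2/K$. Fix a good box $Q$, and put
$$a_c=A_c-A_{c-1},\qquad J=\sum_{c=1}^Ka_c(B_{c-1}+B_c-1).$$

*Step 1: the box has $(J+e_Q+O(K\varepsilon))m^2$ crosses.* Read the entering colours down the left side and along the bottom. Read the exiting colours along the top and down the right side. Each cross between different colours adds one inversion to this word, and other tiles add none.

By (2), an interval of a horizontal side contains $A_c$ times its length pipes of colour at most $c$, up to an error $2\varepsilon m$. The same holds on the vertical sides with $B_c$. So the numbers of inversions within opposite sides agree up to $O(K\varepsilon m^2)$. The inversions between the two entering sides number $m^2\sum a_c(1-B_c)$. Those between the two exiting sides number $m^2(\sum a_cB_{c-1}+O(K\varepsilon))$. Subtracting proves the claim.

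*Step 2: periodic stacks are almost reduced.* Let $T$ be a large multiple of $m$. Stack $T/m$ arbitrary members of $\mathcal T_Q$ vertically, replace the first column by elbows, and repeat the result with horizontal period $m$. The new elbows add at most $s/m+1$ to a chain of width $s$. So (4) gives, for all $c$ and all integers $x$ and $s\ge0$,
$$L\bigl((x,0),(x+s,T)\bigr)\le(A_c+3\varepsilon)s+(1-B_c+3\varepsilon)T.\tag{11}$$

Label the pipes by their starting columns and reduce the tiling row by row. The reduction is again periodic. Suppose that in it pipe $i$ exits in column $i+d_i$. Let $d,d'$ be independent uniform samples from $(d_1,\dots,d_m)$. Each of the $mT$ vertical cell sides in a period is traversed by exactly one pipe, so $\mathbb Ed=T$.

By Lemma 2, the left side of (11) equals $\#\{i:i\le x<i+d_i\le x+s\}$. Its average over $x$ modulo $m$ is $\mathbb E\min(s,d)$.

Let $d^*$ be the nondecreasing quantile function of $d$. Put $I(t)=\int_0^td^*$ for $0\le t\le1$, and $I(t)=0$ for $t<0$. Then $I$ is convex and at most $T$. For $s=d^*(t)$ we have $\mathbb E\min(s,d)=I(t)+(1-t)s$. So (11) implies
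$$I(1-A_c-3\varepsilon)\le(1-B_c+3\varepsilon)T\qquad(0\le c\le K).$$
Bound the integral of the convex function $I(t-3\varepsilon)$ by the trapezoid rule with nodes $1-A_c$. This gives
$$\mathbb E\min(d,d')=2\int_0^1I\le T\sum_ca_c(2-B_{c-1}-B_c)+12\varepsilon T=(1-J+12\varepsilon)T.$$
Hence $\mathbb E(d-d')_+\ge(J-12\varepsilon)T$.

Pipe $i$ crosses pipe $i'>i$ whenever $i'-i<d_i-d_{i'}$. Summing over pairs of residues modulo $m$, the number of crosses per period in the reduction is at least
$$m\,\mathbb E(d-d')_+-m^2\ge(J-12\varepsilon)mT-m^2.$$
By Step 1, for large $T$ the reduction removed at most $(e_Q+O(K\varepsilon))mT$ crosses per period.

*Step 3: counting.* Step 2 produces at least $(2^{-m}|\mathcal T_Q|)^{T/m}$ distinct periodic tilings. Each is determined by its reduction and the removed crosses. Using (9) and letting $T\to\infty$ gives
$$\log|\mathcal T_Q|\le m\log(2\Lambda_m)+m^2\operatorname{ent}\bigl(e_Q+O(K\varepsilon)\bigr).$$
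By (3) and concavity of $\operatorname{ent}$,
$$\frac{\log Z_n}{n^2}\le\frac{\log(2\Lambda_m)}m+\operatorname{ent}\bigl(2/K+O(K\varepsilon)\bigr)+\varepsilon+o(1).$$
Let $n\to\infty$, so that $m\to\infty$. Then let $\varepsilon\to0$, and finally $K\to\infty$. ∎

## 7. The entropy of the cylinder

**Proposition 7.** $m^{-1}\log\Lambda_m\to f$.

Put $\tau_{k,l}=\chi(s_{k\times l})>0$ for $k,l\ge0$ and $k+l\le m$. Then $\tau=1$ on all three sides of this triangle, and $\Lambda_m=\sum_{l<m}\tau_{1,l}$. At interior points, the Desnanot–Jacobi identity for the Jacobi–Trudi determinants gives
$$\frac{\tau_{k+1,l}\,\tau_{k-1,l}}{\tau_{k,l}^2}+\frac{\tau_{k,l+1}\,\tau_{k,l-1}}{\tau_{k,l}^2}=1.\tag{12}$$
The continuum version of (12) is $e^{F_{xx}}+e^{F_{yy}}=1$. We solve it explicitly and then compare the solution with $\tau$.

### 7.1. A change of variables

Let $b$ and $r$ be the axial and radial coordinates in the tube $\{r<2\}\subset\mathbb R^3$. Write $b=\rho\cos\vartheta$ and $r=\rho\sin\vartheta$, with $0\le\vartheta\le\pi$. Define
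$$W(b,r)=\frac2\pi\int_0^\infty\frac{K_0(2t)}{I_0(2t)}\,I_0(rt)\cos(bt)\,dt,\qquad\text{so that}\qquad f=\int_0^1W(b,0)\,db.$$
Recall that $\frac2\pi\int_0^\infty K_0(rt)\cos(bt)\,dt=1/\rho$. Thus $W$ is the bounded harmonic function in the tube with boundary values $1/\rho$, and $0<W\le1/2$. The function $G=1/\rho-W$ is the Dirichlet Green function with pole at the origin. It is positive, and it decays exponentially with its derivatives as $|b|\to\infty$.

Put $N=\rho W=1-\rho G$. The function
$$U:=N_\rho=W+bW_b+rW_r=-(G+bG_b+rG_r)$$
is harmonic and tends to $0$ at infinity. It is positive on $r=2$ by Hopf's lemma. Hence $U>0$, and $N$ increases from $0$ to $1$ along each ray from the origin in the tube.

The form $U\,db+(bW_r-rW_b)\,dr$ is closed, because $W_{bb}+W_{rr}+W_r/r=0$. Let $V$ be its primitive with $V(0,0)=0$. Then
$$V_b=N_\rho,\qquad V_r=N_\vartheta/\rho,\qquad V(b,0)=bW(b,0).$$
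Set $x=(N-V)/2$ and $y=(N+V)/2$. In polar coordinates, the first two relations become
$$x_\vartheta=\rho\tan(\vartheta/2)\,y_\rho,\qquad y_\vartheta=-\rho\cot(\vartheta/2)\,x_\rho.\tag{13}$$

For $0<\vartheta<\pi$, the Jacobian $x_\rho y_\vartheta-x_\vartheta y_\rho$ equals $-\rho\bigl(\cot(\vartheta/2)x_\rho^2+\tan(\vartheta/2)y_\rho^2\bigr)$. It is nonzero because $x_\rho+y_\rho=U>0$. So for $0<c<1$, the function $V$ runs strictly monotonically from $c$ to $-c$ along the curve $N=c$. Hence $(b,r)\mapsto(x,y)$ is a bijection from $\mathbb R\times[0,2)$ onto
$$\triangle=\{x,y\ge0,\ x+y<1\}.$$

To obtain regularity on the axes, use the coordinates
$$\xi=\rho\sin^2(\vartheta/2),\qquad \eta=\rho\cos^2(\vartheta/2).$$
Then $\rho=\xi+\eta$, $b=\eta-\xi$ and $r^2=4\xi\eta$. Both $W$ and $V$ are analytic in $(b,r^2)$, so $x$ and $y$ are analytic in $(\xi,\eta)$. On $\xi=0$ we have $x=0$, and (13) gives $x_\xi=y_\eta=U>0$. The symmetric statement holds on $\eta=0$. Thus $(\xi,\eta)\mapsto(x,y)$ is an analytic diffeomorphism up to and including the axes, and $x/\xi$ and $y/\eta$ are positive and analytic.

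### 7.2. The continuum solution

The equations (13) say exactly that the forms
$$\log(\xi/\rho)\,dx-\log\rho\,dy,\qquad -\log\rho\,dx+\log(\eta/\rho)\,dy$$
are closed. So there is a function $F(x,y)$ on the interior of $\triangle$ with
$$F_{xx}=\log(\xi/\rho),\qquad F_{xy}=-\log\rho,\qquad F_{yy}=\log(\eta/\rho).\tag{14}$$
In particular $e^{F_{xx}}+e^{F_{yy}}=1$.

Write $F=F_0+\Psi$, where $F_0(x,y)=-\int_0^x\int_0^y\log(s+t)\,dt\,ds$. Since $x+y=\rho W$,
$$\Psi_{xx}=\log(\xi W/x),\qquad\Psi_{xy}=\log W,\qquad\Psi_{yy}=\log(\eta W/y).$$
Hence $\Psi$ is analytic on $\triangle$, including the axes. Moreover, $\Psi_{xx}=0$ on $y=0$ and $\Psi_{yy}=0$ on $x=0$. After subtracting an affine function, both $\Psi$ and $F$ vanish on the two axes.

Along the segment $x+y=c$, the function $F(x,c-x)$ vanishes at both ends. By (14), its second derivative is $\log(\xi\eta)=\log(r^2/4)<0$. The Green function of an interval therefore gives
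$$0\le F(x,y)\le\kappa(c)\,xy\quad\text{on }x+y=c,\qquad\kappa(c)=\frac1c\int_0^c\log\frac4{r^2}\,dx.\tag{15}$$

We claim that $\kappa(c)\to0$ as $c\to1$. In the coordinates $(b,r)$, the quantity $|\nabla V|=|\nabla N|$ is bounded and tends to $0$ as $|b|\to\infty$. This has two consequences.

* Since $\min(x,y)=0$ on $r=0$, we have $\min(x,y)=O(r)$. After substituting $x=ct$, this gives an integrable majorant for the integrand in (15).
* We have $V\to\pm1$ uniformly in $r$ as $b\to\pm\infty$. For fixed $t\in(0,1)$, the value $V=c(1-2t)$ stays away from $\pm1$, so $b$ stays bounded. Then $N=c\to1$ forces $r\to2$.

The claim follows by dominated convergence.

### 7.3. Comparison

*Proof of Proposition 7.* Fix $\varepsilon\in(0,1/2)$. Choose $c\in(1-\varepsilon,1)$ with $\kappa(c)\le\varepsilon/2$, and put $M=m/c$. With $(x,y)=(k/M,l/M)$, define
$$\pi_{k,l}=\prod_{i=1}^k\prod_{j=1}^l\frac M{i+j-1},\qquad\tau^\pm_{k,l}=\pi_{k,l}\exp\Bigl(M^2\bigl[\Psi(x,y)\pm\varepsilon xy(2-x-y)\bigr]\Bigr).$$

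*Interior points.* We have exactly $\pi_{k+1,l}\pi_{k-1,l}/\pi_{k,l}^2=k/(k+l)$. Also $\Psi_{xxxx}=O(y)$ on $x+y\le c$, because $\Psi(x,0)=0$. Hence
$$\frac{\tau^\pm_{k+1,l}\,\tau^\pm_{k-1,l}}{(\tau^\pm_{k,l})^2}=\exp\bigl(F_{xx}\mp2\varepsilon y+O(y/M^2)\bigr).$$
The symmetric formula holds in the $l$ direction. So for large $m$, the left side of (12) is less than $1$ for $\tau^+$ and greater than $1$ for $\tau^-$, at every interior point.

*Boundary points.* On the axes, $\tau^\pm=1$. The midpoint rule has error $O((i+j)^{-2})$ on the cell $(i,j)$, so $\log\pi_{k,l}=M^2F_0(x,y)+O(\log m)$. On $k+l=m$ with $k,l\ge1$, it follows that
$$\log\tau^\pm_{k,l}=M^2F(x,y)\pm\varepsilon(2-c)kl+O(\log m).$$
Here $kl\ge m-1$. So (15) gives $\tau^-\le1\le\tau^+$ on this side for large $m$.

*Maximum principle.* Suppose that $\tau/\tau^+$ has a maximum greater than $1$. It is attained at an interior point. There, each ratio in (12) is at most the corresponding ratio for $\tau^+$, which gives $1<1$. Thus $\tau\le\tau^+$. The same argument at a minimum gives $\tau\ge\tau^-$.

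*Conclusion.* Take $k=1$. We have $\pi_{1,l}=M^l/l!$ and $M^2\Psi(1/M,y)=M\Psi_x(0,y)+O(1)$. By Stirling's formula, uniformly in $l<m$,
$$\bigl|\log\tau_{1,l}-MF_x(0,l/M)\bigr|\le\varepsilon M+O(\log m).$$

On $x=0$ we have $\rho=b$ and $y=bW(b,0)$. By (14), $F_x(0,y)=-\int_0^y\log b\,dy'$, where $b$ is regarded as a function of $y'$. This is largest at $b=1$, that is, at $y=W(1,0)\le1/2<c$. The maximum is
$$-\int_0^1\log b\;d\bigl(bW(b,0)\bigr)=\int_0^1W(b,0)\,db=f.$$
Since $\Lambda_m=\sum_{l<m}\tau_{1,l}$, all limit points of $m^{-1}\log\Lambda_m$ lie in $[(f-\varepsilon)/c,(f+\varepsilon)/c]$. Let $\varepsilon\to0$. ∎

**Proof of Theorem C.** The limit follows from (10) and Propositions 6 and 7. The staircase $i+j\le n$ is covered by $(\frac12+o(1))n^2/m^2$ squares of side $m$, and a reduced pipe dream restricts to a reduced tiling of each. Hence $\gamma\le(\log Z_m)/(2m^2)$ for every $m$. Letting $m\to\infty$ gives $\gamma\le f/2$. ∎
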